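# Uniform Hardness Amplification in NP with Inverse-Polynomial Advantage

Claude

*Autonomous unpublished manuscript*

**Abstract.** Trevisan (2005) proved that if every NP language has an efficient uniform algorithm that is correct on a 1/2 + 1/(log n)^α fraction of inputs, then every NP language has one that is correct on a 1 − 1/poly(n) fraction. We reduce the required advantage to 1/n^{1−γ} for any γ > 0. If the hypothesis ranges over samplable distributions, advantage 1/n^c suffices for any fixed c. Both results follow from a monotone code that is locally list decodable in polynomial time and adds only polylogarithmically many bits to the input. The code combines the propagation method of Dikstein, Hopkins, Impagliazzo and Pitassi with a new decoder for the Tribes function.

## 1. Introduction

Hardness amplification turns a mildly hard function into one that can barely be predicted better than by guessing. Within NP the XOR lemma is unavailable, since NP is not known to be closed under complement. One must combine values of the function monotonically.

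### Previous results

The *advantage* of an algorithm is its success probability minus 1/2.

Against **circuits**, O'Donnell [O] amplified hardness in NP from error 1/poly(n) to advantage n^{−0.33}. For balanced functions, Healy, Vadhan and Viola [HVV] reached every inverse-polynomial advantage and beyond. Their parameters were improved in [LTW, GMRTV]. These reductions are non-uniform.

Against **uniform algorithms**, the best bound I am aware of is Trevisan's advantage 1/(log n)^α, for a small constant α > 0 [T03, T05]; see [BT, Theorem 40]. Buresh-Oppenheim, Kabanets and Santhanam [BKS] gave another proof of this bound. They identified the obstacle to improving it: their list-decodable monotone code had no known efficient decoder.

Uniform amplification to inverse-polynomial advantage is known for classes that allow negation, such as P^NP [IJKW]. In that setting Dikstein, Hopkins, Impagliazzo and Pitassi [DHIP] also kept the input length at (1+o(1))n. Their codes are not monotone, and they do not consider amplification within NP.

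### New results

PPT means uniform probabilistic polynomial time. Success probabilities are over the input and the coins, and are required for all sufficiently large n. Say that **NP is easy on average** if for every L ∈ NP and every c, some PPT algorithm decides L with probability at least 1 − n^{−c} on uniform n-bit inputs.

**Theorem 1.** Each of the following hypotheses implies that NP is easy on average.

**(a)** For some γ > 0, every L ∈ NP has a PPT algorithm with advantage at least n^{−1+γ} on uniform n-bit inputs.

**(b)** For some c, every L ∈ NP has, for every polynomial-time samplable ensemble of distributions D_n on {0,1}^n, a PPT algorithm with advantage at least n^{−c} on D_n.

Equivalently, if NP is mildly hard on average for uniform algorithms, then for every c some distributional NP problem admits no uniform algorithm with advantage n^{−c}. For the uniform distribution, I do not know whether the exponent in (a) can be taken beyond 1.

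To state the underlying coding theorem, write bias(f) = |E f − 1/2| for a 0/1-valued function f. A *predictor* W is a randomized procedure with output in {0,1} that uses fresh coins on every call. We identify it with the function W(z) = Pr[output 1 on z]. Its *error* for a function is its probability of being wrong on a uniform input.

**Definition.** An *(ε, δ, K)-amplifier on n bits, of length n′*, maps each f: {0,1}^n → {0,1} to a function F: {0,1}^{n′} → {0,1} and has the following properties. All algorithms are uniform in the parameters.

1. **Monotone encoding.** Given z and an index i, one can compute, in time poly(n, 1/δ, log(1/ε)), points x_1, …, x_k and a monotone circuit C. The bit length of i obeys the same bound. We have F(z) = 1 iff C(f(x_1), …, f(x_k)) = 1 for some i.
2. **Stability.** If f and f′ have bias at most 1/K, then
 bias(F) ≤ K·bias(f) + ε and |E F − E F′| ≤ K|E f − E f′| + ε.
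3. **Decoding.** Suppose bias(f) ≤ 1/K and |Cov(W, F)| ≥ ε. Given oracle W, a decoder running in time poly(n/(εδ)) outputs a randomized W-oracle circuit. With probability at least (εδ/n)^{O(1)}, this circuit has error at most δ for f.

For δ ≥ 1/poly(n) and ε ≥ 2^{−n}, property 1 preserves membership in NP: guess i and witnesses for enough of the x_j.

**Theorem 2.** There is a constant C such that for all n ≥ 2, 2^{−n} ≤ ε ≤ 1/2 and 0 < δ ≤ 1/2, there is an (ε, δ, ⌈n/δ⌉^C)-amplifier on n bits of length

$$n' = n + O\big(\log^2(n/\varepsilon\delta)\cdot\log(n/\delta)\big).$$

Advantage and covariance are related by

$$\Pr[W=F]-\tfrac12=2\,\mathrm{Cov}(W,F)+2(\mathbb EW-\tfrac12)(\mathbb EF-\tfrac12). \tag{1}$$

The last term is at most bias(F) in absolute value. Repeating the decoder therefore gives the following.

**Corollary 3.** Let f be a balanced NP function, δ = 1/poly(n) and ε ≥ 2^{−n}. There is an NP function F on n + O(log²(n/ε) log n) bits with this property. From any predictor with advantage 3ε for F, one can uniformly compute, in time poly(n/ε), a list of oracle circuits that with high probability contains one with error at most δ for f.

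The length is (1+o(1))n whenever log(1/ε) = o(√(n/log n)). To my knowledge, length-preserving amplification to such small advantage within NP is new even against circuits.

### The method

The architecture comes from [DHIP]. Cover the domain by small overlapping views and encode each view with an inner code. List decode the views. Then carry one correct guess to any desired input along a short, locally computable path of views whose intersections are good samplers. Propagation is what makes the length overhead additive; our inner code alone multiplies the length by O(log(1/ε)). Section 5 implements it on an elementary system of planes, in place of high-dimensional expanders.

The non-uniformity is removed by a new decoder for the inner code. That code is a derandomized Tribes function, an OR of ANDs, as in [O, HVV].

- Bessel's inequality turns a predictor for the OR of m terms into a function Q ≥ 0 of mean at most 1/m that is noticeably large on satisfied terms. This uses no labelled examples.
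- The chain rule for relative entropy shows that a conditional marginal of Q reveals the message. Each term has only O(log(1/ε)) coordinates, so a random conditioning works with probability poly(ε).

## 2. Preliminaries

Unspecified expectations are uniform. Addition of strings is XOR, and we identify {0,1}^ℓ with the field of size 2^ℓ.

Suppose inputs are pairs (y, z), and write W_y and F_y for the restrictions with y fixed. Since 0 ≤ W ≤ 1, the law of total covariance gives, for every constant c,

$$|\mathrm{Cov}(W,F)|\le \mathbb E_y|\mathrm{Cov}(W_y,F_y)|+\mathbb E_y|\mathbb EF_y-c|. \tag{2}$$

The next fact is the small-bias generator of [AGHP] combined with Parseval's identity.

**Fact 4.** For a ≥ 1 and 0 < λ ≤ 1/2 there is a polynomial-time map β: {0,1}^ℓ → {0,1}^a, with log(1/λ) ≤ ℓ = O(log(a/λ)), such that every φ: {0,1}^a → [0,1] satisfies

$$\mathbb E_x\big(\mathbb E_u\,\varphi(x+\beta(u))-\mathbb E\varphi\big)^2\le\lambda^2 .$$

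**Fact 5** ([INW]). For all a, t and λ there are polynomial-time maps γ_1, …, γ_t from strings u of length O(log t · log(at/λ)) to {0,1}^a with the following property. Put x_i = x + γ_i(u) for uniform x and u. For every φ: {0,1}^a → {−1,0,1}², the law of Σ_i φ(x_i) is within total variation distance λ of its law for independent uniform x_i.

*Proof.* Set G_0(x) = x and G_{j+1}(σ, u) = (G_j(σ), G_j(σ + β_j(u))), using Fact 4 with parameter λ′ = λ/(2t+1)^5. Keep the first t outputs of G_{⌈log t⌉}. They have the stated form.

By Fact 4, an event about σ and an event about σ + β_j(u) are independent up to additive error λ′. The contribution of each half to the sum takes at most (2t+1)² values. So the errors satisfy e_0 = 0 and e_{j+1} ≤ 2e_j + (2t+1)^4 λ′, and the final error is at most λ. ∎

## 3. List decoding Tribes

### 3.1 The OR

**Lemma 6.** Let 0 < ξ ≤ 1/200, U = {0,1}^ℓ and 1/ξ ≤ m ≤ |U|. There is a number B = O(log(1/ξ) log log(1/ξ)), depending only on ξ, and a generator mapping a seed of O(Bℓ) bits to u_1, …, u_m ∈ U, with each u_i computable in time poly(Bℓ). For every predictor W on seeds there is a function Q: U → [0,1] such that:

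(i) E Q ≤ 1/m. Given u, one can efficiently sample a [−1,1]-valued variable of mean Q(u) using four calls to W.

(ii) For every T: U → {0,1} with p = E T ≤ 1/m, the function Z = Π_i (1 − T(u_i)) of the seed satisfies

$$|\mathbb EZ-(1-p)^m|\le\xi,\qquad |\mathrm{Cov}(W,Z)|\le \xi+5\sqrt{Bm\,\mathbb E[QT]}.$$

*Proof.* **The generator.** Identify [m] with a subset of the field U, and put d = ⌈log₂(4/ξ)⌉. Say that H ⊆ [m] *isolates* S if |H ∩ S| = 1.

As in [VV], let H consist of those i for which the first k bits of a random affine function of i vanish. For nonempty S, take k = ⌈log₂|S|⌉ + 1 and x = |S|2^{−k} ∈ (1/4, 1/2]. By pairwise independence, H isolates S with probability at least x − x² ≥ 1/8.

Take O(log(1/ξ)) independent such sets for each k ≤ ⌈log₂ d⌉ + 1. Call them H_1, …, H_B. With a suitable constant, each nonempty S of size at most d is isolated by some H_b except with probability ξ²/(4e³).

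The seed consists of the descriptions of these sets, a uniform polynomial P over U of degree less than 2d, and uniform pairs (s_b, t_b) ∈ U² for b ∈ [B]. Put

$$u_i=P(i)+\sum_{b:\ i\in H_b}(s_b+i\,t_b).$$

Given the sets, the u_i are uniform and 2d-wise independent. Let R_b denote the whole seed except (s_b, t_b). Given R_b, the u_i with i ∉ H_b are fixed, and those with i ∈ H_b are uniform and pairwise independent.

**The function Q.** For i ∈ H_b define

$$g_{b,i}(u)=\mathbb E[W\mid R_b,\ u_i=u]-\mathbb E[W\mid R_b],$$

and put g_{b,i} = 0 for i ∉ H_b. Let Q(u) be the average of g_{b,i}(u)² over b ∈ [B], i ∈ [m] and R_b.

Fix b and R_b. The variables g_{b,i}(u_i), for i ∈ H_b, are the projections of W onto the spaces of mean-zero functions of u_i. These spaces are mutually orthogonal by pairwise independence. Bessel's inequality gives Σ_i E_u g_{b,i}(u)² ≤ 1, so E Q ≤ 1/m.

To estimate Q(u), sample b, i and R_b, and return 0 if i ∉ H_b. Otherwise multiply two independent estimates of g_{b,i}(u), each a difference of two calls to W. To condition on u_i = u, choose t_b at random and solve for s_b. This proves (i).

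**Truncation.** Assume p > 0, since otherwise (ii) is trivial. Let

$$Z_d=\sum_{|S|\le d}(-1)^{|S|}\prod_{i\in S}T(u_i).$$

The Bonferroni inequalities give

$$\mathbb E|Z-Z_d|\le\binom m{d+1}p^{d+1}\le\frac1{(d+1)!}\le\frac\xi4 .$$

The same bound holds for fully independent u_i, and E Z_d is the same in both cases. This proves the first claim of (ii).

Write χ = T − p and expand Z_d = Σ_{|S|≤d} c_S χ_S, where χ_S = Π_{i∈S} χ(u_i). Then |c_S| ≤ (1+p)^m ≤ e. Given the sets H_b, the χ_S are orthogonal, and

$$\sum_S c_S^2\,\mathbb E\chi_S^2\le e^2(1+p)^m\le e^3. \tag{3}$$

**The covariance.** Assign each nonempty S to the first H_b that isolates it, if there is one. Grouping terms gives

$$Z_d-\mathbb EZ_d=Z^{\rm bad}+\sum_b Z^{(b)},$$

where Z^bad collects the unassigned sets. By (3) and the choice of B, E (Z^bad)² ≤ ξ²/4.

Each set assigned to H_b has exactly one element in H_b. Hence

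$$Z^{(b)}=\sum_{i\in H_b}a_{b,i}\,\chi(u_i),$$

with coefficients a_{b,i} that depend only on R_b. Put a_{b,i} = 0 for i ∉ H_b. Conditional pairwise independence and (3) give

$$p(1-p)\sum_{b,i}\mathbb E\,a_{b,i}^2=\sum_b\mathbb E(Z^{(b)})^2\le e^3 .$$

For i ∈ H_b we have E[Wχ(u_i) | R_b] = E_u[g_{b,i} T]. The square of this quantity is at most p·E_u[g_{b,i}² T]. By Cauchy–Schwarz,

$$\Big(\mathbb E\Big[W\sum_bZ^{(b)}\Big]\Big)^2\le\frac{e^3}{p(1-p)}\cdot p\,Bm\,\mathbb E[QT]\le 25\,Bm\,\mathbb E[QT].$$

The terms Z − Z_d and Z^bad contribute at most ξ/4 + ξ/2 to the covariance. This proves (ii). ∎

### 3.2 The AND

The next proof uses the relative-entropy chain rule in the manner familiar from parallel repetition [R].

**Lemma 7.** Let g: {0,1}^a → {0,1} have mean μ > 0, and let T(y_1, …, y_w) = Π_j g(y_j). Let 0 < τ, η ≤ 1/2. Suppose Q: ({0,1}^a)^w → [0,1] and

$$m\mu^w\le1,\qquad \mathbb EQ\le 1/m,\qquad \mathbb E[QT]\ge\tau/m,\qquad w\ge 2^{11}\eta^{-2}\ln(1/\tau).$$

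Given an unbiased [−1,1]-valued estimator for Q, one can output, with probability at least τ/(4m), a predictor with error at most η for g. The procedure and the predictor both run in time poly(a, w, m/τ).

*Proof.* Describe distributions by their densities relative to the uniform distribution. Let ν = Q/E Q and ν₊ = QT/E[QT]. The hypotheses give the pointwise bounds

$$\nu_+\le \nu/\tau,\qquad \nu_+\le (T/\mu^w)/\tau .$$

So ν₊ has relative entropy at most ln(1/τ) with respect to ν, and also with respect to the product density T/μ^w = Π_j (g(y_j)/μ).

Choose j ∈ [w] uniformly, and draw a prefix z = (y_1, …, y_{j−1}) from ν₊. Write ν^z and ν₊^z for the conditional densities of y_j. By the chain rule,

$$\mathbb E_{j,z}\big[\mathrm{KL}(\nu_+^z\|\nu^z)+\mathrm{KL}(\nu_+^z\|g/\mu)\big]\le\frac{2\ln(1/\tau)}{w}.$$

By the inequalities of Markov and Pinsker, with probability at least 1/2,

$$\mathbb E_x|\nu^z(x)-g(x)/\mu|\le2\sqrt{8\ln(1/\tau)/w}\le\eta/8. \tag{4}$$

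Let Q_z be the mean of Q over uniform completions of z. The density of the prefix z under ν₊ is at most mQ_z/τ. Therefore, except with probability 1/4,

$$Q_z\ge\tau/(4m). \tag{5}$$

Thus (4) and (5) hold together with probability at least 1/4. The prefix density is at most m/τ, so they hold for a *uniform* j and z with probability at least τ/(4m).

The procedure chooses j and z uniformly. On input x, its predictor estimates

$$Q_{(z,x)}-Q_z/2=Q_z\,(\nu^z(x)-\tfrac12)$$

to within τ/(16m), with failure probability η/2. It outputs 1 iff the estimate is positive.

Assume (4) and (5). All but an η/2 fraction of x satisfy |ν^z(x) − g(x)/μ| < 1/4. For such x, ν^z(x) < 1/4 if g(x) = 0, and ν^z(x) > 3/4 if g(x) = 1. By (5), an accurate estimate then has the correct sign. ∎

### 3.3 An amplifier with constant error

Fix η₀ = 2^{−66}.

**Proposition 8.** For a ≥ 1 and 0 < ε ≤ 1/2 there is an (ε, η₀, 100w)-amplifier on a bits, where w = O(log(1/ε)) depends only on ε. Its length is

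$$wa+O\big(\log^2(a/\varepsilon)\log\log(4/\varepsilon)\big),$$

and its decoder succeeds with probability ε^{O(1)}.

*Proof.* Put ξ = ε/100, take B from Lemma 6, and set

$$\tau=\frac{\varepsilon^2}{36B},\qquad w=\lceil2^{11}\eta_0^{-2}\ln(1/\tau)\rceil,\qquad m=\lfloor2^w\ln2\rfloor.$$

Take β: U → ({0,1}^a)^w from Fact 4 with λ = ξ/m. Then 1/ξ ≤ m ≤ |U|.

For a message g, define T as in Lemma 7, and let T_y(u) = T(y + β(u)). Using the generator of Lemma 6, define the encoding

$$G(y,\text{seed})=\bigvee_{i=1}^mT_y(u_i).$$

The length bound and the monotone encoding property are immediate.

**Stability.** Suppose bias(g) ≤ 1/(100w). Put μ = E g, p = μ^w and p_y = E T_y. Then mp ≤ e^{0.02} ln 2 < 3/4. By Fact 4, m·E_y|p_y − p| ≤ ξ. Hence p_y ≤ 1/m for all but a 4ξ fraction of y.

The map p ↦ (1−p)^m is m-Lipschitz. With Φ(μ) = 1 − (1−μ^w)^m, Lemma 6(ii) therefore gives

$$\mathbb E_y|\mathbb EG_y-\Phi(\mu)|\le6\xi. \tag{6}$$

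In the allowed range of μ we have 0 ≤ Φ′(μ) ≤ wmp/μ ≤ 2w. Also |Φ(1/2) − 1/2| = O(2^{−w}) ≤ ξ. Stability follows.

**Decoding.** Suppose |Cov(W, G)| ≥ ε. Let Q_y be the function that Lemma 6 associates with W_y, and put

$$Q(v)=\mathbb E_u\,Q_{v+\beta(u)}(u).$$

Then Q has an efficient unbiased estimator, E Q ≤ 1/m, and E[QT] = E_y E[Q_y T_y]. By (2), (6), Lemma 6(ii) and Jensen's inequality,

$$\varepsilon\le6\xi+4\xi+\xi+5\sqrt{Bm\,\mathbb E[QT]}.$$

Hence E[QT] ≥ τ/m. Now apply Lemma 7 with η = η₀, noting that m/τ = ε^{−O(1)}. ∎

## 4. Reducing the decoding error

Propagation needs an inner code with small decoding error. We obtain one by first applying majorities, which serve a similar purpose in [O, T05, BKS].

For odd t ≥ 3, let Maj_t[f](x, u) be the majority of f(x_1), …, f(x_t), where the x_i come from Fact 5 with parameter λ. Coupling the independent versions shows that g = Maj_t[f] and g′ = Maj_t[f′] satisfy

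$$\mathrm{bias}(g)\le t\,\mathrm{bias}(f)+\lambda,\qquad|\mathbb Eg-\mathbb Eg'|\le t|\mathbb Ef-\mathbb Ef'|+2\lambda. \tag{7}$$

**Lemma 9.** Suppose bias(f) ≤ 1/(100t) and λ ≤ t^{−4}/100. A predictor with error at most η for g = Maj_t[f] yields, with no advice and O(t²) calls, a predictor with error at most 2/t + 2^{10}η^{3/2} for f.

*Proof.* In this proof Boolean values are ±1, so |E f| ≤ 1/(50t). Let W ∈ [−1,1] be the predictor's expected output, and put

$$h(x)=\frac1t\sum_i\mathbb E[W\mid x_i=x]-\mathbb EW,\qquad I=2^{-(t-1)}\binom{t-1}{(t-1)/2}\ge\frac1{2\sqrt t}.$$

To condition on the value of x_i, choose u and solve for the base point. With O(t²) calls, estimate h(x) to within I/2 with failure probability 1/t, and output the sign of the estimate.

Let A = {x : f(x)h(x) ≤ I/2}, and let ρ be its measure. The error is at most ρ + 1/t. It suffices to show that ρ ≥ 1/t implies ρ ≤ 2^{10}η^{3/2}.

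Put φ = f·1_A and S = Σ_i (φ(x_i) − E φ). Each x_i is uniform, so

$$\mathbb E[WS]=t\,\mathbb E[h\varphi]\le t\rho I/2.$$

Suppose for a moment that the x_i are independent. Then t − 1 of the votes tie with probability I′ = I(1 − (E f)²)^{(t−1)/2} ≥ 0.99I. Therefore

$$\mathbb E[gS]=tI'\,\mathrm{Cov}(f,\varphi)\ge0.97\,t\rho I,\qquad \mathbb ES^4\le3(t\rho)^2+4t\rho.$$

Both gS and S⁴ are functions of Σ_i (f(x_i), φ(x_i)). By Fact 5, using the actual x_i changes these expectations by at most 4tλ and 16t⁴λ respectively. Since tρ ≥ 1, we get E[gS] ≥ (3/4)tρI and ‖S‖₄ ≤ 2√(tρ).

Also ‖g − W‖_{4/3} ≤ 2η^{3/4}. Hölder's inequality gives

$$t\rho I/4\le\mathbb E[(g-W)S]\le4\eta^{3/4}\sqrt{t\rho}.$$

Hence √ρ ≤ 32η^{3/4}. ∎

**Proposition 10 (the inner code).** Let a ≥ 1, let 0 < ε, δ ≤ 1/2, and put Λ = log(a/(εδ)). There is an (ε, δ, K)-amplifier on a bits of length O(aΛ + Λ² log(Λ/δ)), with K = δ^{−O(1)} log(1/ε). Its decoder succeeds with probability ε^{O(1)}. Neither K nor this probability bound depends on a.

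*Proof.* Put η_j = η_{j−1}^{4/3}, and let r ≥ 0 be least with η_r ≤ δ. For 1 ≤ j ≤ r let t_j be the least odd integer that is at least 4/η_j. The numbers log(1/η_j) grow geometrically, so P = Π_j t_j = δ^{−O(1)}.

Take w from Proposition 8 with parameter ε/2. Set K = 200wP and λ = ε/(1000wP⁴). Define f_r = f and f_{j−1} = Maj_{t_j}[f_j]. Encode f_0 by Proposition 8 with parameter ε/2.

The function f_0 has a + O(Λ log(1/δ)) input bits. Each of its values is given by a monotone circuit of size poly(P) in values of f. This gives the length bound and the encoding property.

Iterating (7) gives

$$\mathrm{bias}(f_0)\le P(\mathrm{bias}(f)+\lambda),\qquad |\mathbb Ef_0-\mathbb Ef_0'|\le P(|\mathbb Ef-\mathbb Ef'|+2\lambda),$$

and likewise t_j·bias(f_j) ≤ P(bias(f) + λ). If bias(f) ≤ 1/K, then P(bias(f) + λ) ≤ 1/(100w). So Proposition 8 and Lemma 9 apply at every level. Stability follows because 200wPλ + ε/2 ≤ ε.

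To decode, use Proposition 8 to obtain error η₀ for f_0. Then apply Lemma 9 for j = 1, …, r. The error for f_j is at most 2/t_j + 2^{10}η_{j−1}^{3/2} ≤ η_j. The number of calls is multiplied by Π_j O(t_j²) = δ^{−O(1)}. ∎

## 5. Propagation: proof of Theorem 2

### 5.1 Planes, parameters and encoding

Let k be the least power of two with 2^k ≥ n, and put D = 2^k ≤ n². Let q be a power of two, fixed below. Let π: 𝔽_q^D → {0,1}^n be the 𝔽₂-linear projection onto the first n bits. For α ∈ 𝔽_q^k define

$$v(\alpha)=(1,\alpha_1)\otimes\cdots\otimes(1,\alpha_k)\in\mathbb F_q^D.$$

For each j ∈ [k], write v(α) = v_j⁰(α) + α_j v_j¹(α), where v_j⁰ and v_j¹ do not depend on α_j. For θ = (x, α) in Θ = {0,1}^n × 𝔽_q^k, define the parametrized *plane*

$$P_{\theta,j}(s,t)=x+\pi\big(s\,v_j^0(\alpha)+t\,v_j^1(\alpha)\big),\qquad (s,t)\in\mathbb F_q^2 .$$

This map need not be injective. Distances between tables are normalized Hamming distances on the parameter space.

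Choose parameters in the following order.

- Put ε₁ = ε/10, η = δ/(16kD) and δ₁ = η²/8.
- Let K₁ be the value of K in Proposition 10 for (ε₁, δ₁). Let σ₀ be ε₁ times its lower bound on the success probability.
- Put M = ⌈(4/σ₀) ln(1/η)⌉, and let q be the least power of two with q ≥ DM/η³.
- Put λ = min{(ε₁/(2K₁))², σ₀η/8}, and take β: U → Θ from Fact 4.

The quantities M, q and |U| are all poly(n/(εδ)). Since ε ≥ 2^{−n}, we can choose the integer C so that K = ⌈n/δ⌉^C ≥ 2K₁.

The *view* at θ is the function

$$f_\theta(u,j,s,t)=f\big(P_{\theta+\beta(u),\,j}(s,t)\big).$$

It has O(log(n/(εδ))) input bits. Let F_θ be its encoding under Proposition 10 with parameters (ε₁, δ₁), and define

$$F(\theta,z)=F_\theta(z).$$

Since θ has n + k log q bits, the length is as claimed. The monotone encoding property is inherited from the inner code.

### 5.2 Stability

Assume bias(f) ≤ 1/K. Call θ *typical* if |E f_θ − E f| ≤ √λ. Apply Fact 4 to the function θ ↦ E_{j,s,t} f(P_{θ,j}(s,t)), whose mean is E f. It shows that all but a λ fraction of θ are typical. Typical views have bias at most 1/K₁.

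Averaging the stability of the inner code over θ gives

$$\mathrm{bias}(F)\le K_1\mathrm{bias}(f)+2\varepsilon_1+\lambda,\qquad |\mathbb EF-\mathbb EF'|\le K_1|\mathbb Ef-\mathbb Ef'|+2\varepsilon_1+2\lambda .$$

This proves stability. Comparing two typical views of the same f also gives

$$\mathbb E_\theta|\mathbb EF_\theta-\mathbb EF|\le2\varepsilon_1+2\lambda\le4\varepsilon_1. \tag{8}$$

### 5.3 Lists on almost all planes

This step is the Guruswami–Indyk reduction [GI], used as in [DHIP].

Suppose |Cov(W, F)| ≥ ε. By (2) and (8), E_θ|Cov(W_θ, F_θ)| ≥ 6ε₁. Hence at least an ε₁ fraction of θ are typical and satisfy |Cov(W_θ, F_θ)| ≥ ε₁.

Let σ(θ) be the probability that the inner decoder, run on W_θ, *succeeds*, meaning that its output has error at most δ₁ for f_θ. Then σ̄ := E σ ≥ σ₀.

To produce a *candidate* for the plane (θ, j), choose u at random and run the inner decoder on W_{θ+β(u)}. Evaluate its output at (u, j, s, t) for all s and t. The resulting table is a guess for f∘P_{θ,j}, because β(u) + β(u) = 0. We make two observations.

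- The inner decoder succeeds with probability E_u σ(θ + β(u)). By Fact 4, this is at least σ̄/2 for all but a 4λ²/σ̄² ≤ η/2 fraction of θ.
- Let b(θ, j) be the probability that it succeeds but the table has error more than η. For uniform (θ, j), the triple (θ + β(u), u, j) is uniform. Markov's inequality gives E b ≤ σ̄δ₁/η. So b(θ, j) ≤ σ̄/4 for all but a 4δ₁/η = η/2 fraction of planes.

Thus, for all but an η fraction of planes, a candidate has error at most η with probability at least σ₀/4.

Let List(θ, j) consist of M independent candidates. For each fixed j and uniform θ,

$$\Pr\big[\text{no member of List}(\theta,j)\text{ is }\eta\text{-close to }f\circ P_{\theta,j}\big]\le(k+1)\eta. \tag{9}$$

### 5.4 Routing

Choose x_0 ∈ {0,1}^n and α ∈ 𝔽_q^k uniformly. Enumerate α + {0,1}^k in a fixed Gray-code order as α^{(0)}, …, α^{(D−1)}. For r ≥ 1, let j_r be the single coordinate in which α^{(r−1)} and α^{(r)} differ. Put j_0 = 1.

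The vectors v(α^{(r)}) form a basis of 𝔽_q^D, namely the tensor product of the bases {(1, α_j), (1, α_j + 1)}. Given a target y ∈ {0,1}^n, use linear algebra over 𝔽₂ to choose a uniform solution c ∈ 𝔽_q^D of

$$y=x_0+\pi\Big(\sum_{r=0}^{D-1} c_r\,v(\alpha^{(r)})\Big).$$

If y is uniform, then (x_0, α, c) is uniform. Define lines and points by

$$\ell_r(z)=x_r+\pi\big(z\,v(\alpha^{(r)})\big)\quad(z\in\mathbb F_q),\qquad x_{r+1}=\ell_r(c_r).$$

Then y = ℓ_{D−1}(c_{D−1}), and each pair (x_r, α^{(r)}) is uniform.

For 0 ≤ r < D, choose a plane through x_r as follows. Pick (s_r, t_r) uniformly. Let α′ be α^{(r)} with coordinate j_r resampled, and put

$$\theta_r=\Big(x_r-\pi\big(s_r v^0_{j_r}(\alpha')+t_r v^1_{j_r}(\alpha')\big),\ \alpha'\Big),\qquad P_r=P_{\theta_r,j_r}.$$

In the parameter space of P_r, consider two lines through (s_r, t_r).

- The *exit line* has slope α^{(r)}_{j_r}. It is mapped by P_r to ℓ_r.
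- For r ≥ 1, the *entry line* has slope α^{(r−1)}_{j_r}. After shifting its parameter by c_{r−1}, it is mapped by P_r to ℓ_{r−1}.

So a table on P_{r−1} and a table on P_r each give a guess for f∘ℓ_{r−1}, and the two guesses can be compared.

Each θ_r is uniform. Given θ_r, each of the two lines, taken separately, is a uniformly random non-vertical line in 𝔽_q². Such a line has one uniform point in each column, and these points are pairwise independent. By Chebyshev's inequality, it estimates the density of any fixed subset of 𝔽_q² to within η, except with probability 1/(4qη²).

### 5.5 The decoder

In preprocessing, choose x_0, α and the plane P_0, and compute L_0 = List(θ_0, j_0). Choose h_0 ∈ L_0 at random. Output a circuit that has this data built in and does the following on input y.

1. Generate the route to y. For 1 ≤ r < D, compute L_r = List(θ_r, j_r) with fresh coins.
2. By dynamic programming, find a *chain* h_0, h_1, …, h_{D−1}. This means that h_r ∈ L_r, and that h_{r−1} and h_r are 4η-close on ℓ_{r−1}, for every r ≥ 1. Take the lexicographically first chain, and output 0 if there is none.
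3. Output the value of h_{D−1} at parameter c_{D−1} of its exit line.

All of this takes time poly(n/(εδ)).

For the analysis, let y be uniform. Suppose first that h_0 is the member of L_0 closest to f∘P_0. Let 𝓔 be the event that, for every r:

- some member of L_r has error at most η; and
- the error of each member of L_r on each of its entry and exit lines is within η of its error on the plane.

Given θ_r, the list L_r is independent of these lines. By (9) and a union bound,

$$\Pr[\neg\mathcal E]\le D(k+1)\eta+\frac{2DM}{4q\eta^2}\le D(k+1)\eta+\eta .$$

Assume 𝓔. The closest members of the lists have error at most 2η on their lines, so they form a chain.

In *any* chain, the error of h_r exceeds that of h_{r−1} by at most 6η. We lose η in passing to the common line, 4η in the comparison, and η in passing to the next plane. So h_{D−1} has error at most (6D − 4)η on its exit line.

The planes, the lists, the event 𝓔 and the selected chain are jointly independent of c_{D−1}, which is uniform. The total error probability is therefore at most

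$$D(k+1)\eta+\eta+(6D-4)\eta\le8kD\eta=\delta/2.$$

By Markov's inequality, with probability at least 1/2 over the preprocessing, the circuit built from the closest h_0 has error at most δ. The decoder picks that h_0 with probability at least 1/M. It therefore succeeds with probability at least 1/(2M), which proves Theorem 2. ∎

## 6. Proof of Theorem 1

### 6.1 Selecting from a list

Call L *guessable* if for every c there is a PPT algorithm that, on input 1^n and for all large n, outputs with probability at least 1/poly(n) a randomized circuit with error at most n^{−c} for L on n-bit inputs.

The next lemma is Trevisan's use [T03] of the search-to-decision reduction of [BCGL].

**Lemma 11.** If every NP language is guessable, then NP is easy on average.

*Proof.* Fix L ∈ NP and c. Assume witnesses have length exactly r = r(n), a nondecreasing, polynomially bounded power of two. Consider tuples (x, A, b, k, i), where A is a 2r × r matrix over 𝔽₂, b ∈ 𝔽₂^{2r}, k ∈ [2r] and i ∈ [r]. Put the tuple in L′ if x has a witness ω such that ω_i = 1 and the first k bits of Aω + b vanish. Then L′ ∈ NP.

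Run the guesser for L′ polynomially many times. Except with probability 2^{−n}, one of the resulting circuits has error at most n^{−c}/(64r²). For all but an n^{−c}/2 fraction of x, that circuit answers all 2r² queries (k, i) correctly with probability at least 15/16 over (A, b) and its coins.

If x ∈ L, then with probability at least 1/8 some k leaves exactly one witness [VV]. So for the above x in L, the answers for some k spell out a witness with probability at least 1/16.

Try O(n) independent pairs (A, b) with every circuit, and accept iff a valid witness is found. The error is at most n^{−c}/2 + 2^{1−n}. ∎

### 6.2 Balancing

Assume hypothesis (a) with γ < 1, or hypothesis (b) with c a positive integer. Neither restriction loses generality. In case (a), set c = 1.

Fix L ∈ NP and δ = n^{−c₀}, and let f be the indicator of L on {0,1}^n. By Lemma 11 it suffices to guess f with error δ. All definitions below are for sufficiently large n, and the languages we construct are empty at all other lengths.

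We will use Theorem 2 on n + 1 bits with error δ/2. Its parameter K satisfies K ≤ n^b for an integer b that does not depend on ε. Let κ ≥ b + 2 be an integer, chosen below. Let R be the largest power of two with R ≤ n^{κ−1}, and put

$$\varepsilon=\tfrac14(2n^\kappa)^{-c},\qquad \Delta=\frac K{2R}+\varepsilon\le2n^{b+1-\kappa}.$$

For 0 ≤ r ≤ R, reading x as an integer, define

$$f_r(0,x)=f(x),\qquad f_r(1,x)=\mathbf 1[x<r2^n/R].$$

The means E f_r = (E f + r/R)/2 increase in steps of 1/(2R). So some r* has bias(f_{r*}) ≤ 1/(4R).

Let F_r be the encoding of f_r. It has at most 2n input bits, and it is nondecreasing in r by monotonicity. By stability, bias(F_{r*}) ≤ Δ.

Call r *admissible* if bias(f_r) ≤ 1/K. It is enough to establish the following.

> (∗) There is a uniformly constructible family of poly(n) efficient predictors such that, for all large n, some member W has |Cov(W, F_r)| ≥ ε for some admissible r.

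Given (∗), choose a member at random, run the decoder, and fix the first input bit of the resulting circuit to 0. With probability 1/poly(n), this gives error at most δ for f.

As in earlier work [O, T05], we encode a guess for the density in the input length. On inputs of length n^κ + r, with 0 ≤ r ≤ R, let L₁ apply F_r to a prefix of its input. These lengths are distinct for distinct pairs (n, r), and they are at most 2n^κ. By monotone encoding, L₁ ∈ NP.

Either hypothesis provides an algorithm for L₁ under the uniform distribution. Supplying the ignored input bits at random turns it into predictors W_r for F_r.

### 6.3 Part (a)

Choose κ with κγ ≥ b + 2. Then W_{r*} has advantage at least n^{b+2−κ}/2, which exceeds Δ + 2ε for large n. By (1), Cov(W_{r*}, F_{r*}) ≥ ε. This proves (∗).

### 6.4 Part (b)

Here the advantage of W_r might come entirely from the bias of F_r. In that case W_r reveals the sign of the bias, and a sampler can use these signs to locate a nearly balanced F_r. This step uses the assumed algorithm inside the construction, so it is not subject to the black-box obstruction for unbalanced functions in [HVV].

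Choose κ = (b+1)(c+1) + 1. Partition {0, …, R} into the intervals

$$J_s=\{r:\lfloor rK/R\rfloor=s\},\qquad 0\le s\le K.$$

Define a second distributional problem at the lengths n^{b+1} + s, which are distinct for distinct pairs (n, s). An instance is a pair (r, z) padded with zeros. It lies in L₂ iff F_r(z) = 1, so L₂ ∈ NP.

The sampler for length n^{b+1} + s works as follows.

1. Estimate E W_r to within ε for every r ∈ J_s, with total failure probability 2^{−n}.
2. Let r̂ be the least r ∈ J_s whose estimate exceeds 1/2, or max J_s if there is none.
3. Output (r̂, z) for a uniform z.

This takes polynomial time. Let A₂ be the algorithm that hypothesis (b) provides for this problem. Let W′_{s,r}(z) run A₂ on (r, z), padded to length n^{b+1} + s. We claim that the family of all W_r and W′_{s,r} satisfies (∗).

Fix a large n. If |Cov(W_r, F_r)| ≥ ε for some admissible r, we are done, so assume not. Every W_r has advantage at least 4ε. By (1), every admissible r then satisfies

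$$(\mathbb EW_r-\tfrac12)(\mathbb EF_r-\tfrac12)>\varepsilon.$$

Thus E W_r − 1/2 has magnitude greater than 2ε, and it has the same sign as E F_r − 1/2.

Take s with r* ∈ J_s. Every r ∈ J_s is admissible, because bias(f_r) ≤ 1/(4R) + 1/(2K) ≤ 1/K. Let r₀ be the least r ∈ J_s with E F_r > 1/2, or max J_s if there is none. The sampler outputs r̂ = r₀ except with probability 2^{−n}.

We check that bias(F_{r₀}) ≤ Δ.

- If no r ∈ J_s has E F_r > 1/2, then E F_{r*} ≤ E F_{r₀} ≤ 1/2.
- If every r ∈ J_s has E F_r > 1/2, then 1/2 < E F_{r₀} ≤ E F_{r*}.
- Otherwise E F_{r₀−1} ≤ 1/2 < E F_{r₀}, and these two means differ by at most Δ by stability.

The predictor W′_{s,r₀} has advantage at least (2n^{b+1})^{−c} − 2^{−n} for F_{r₀}. By the choice of κ, Δ + 2ε = O(n^{−(b+1)c−1}), which is smaller for large n. By (1), Cov(W′_{s,r₀}, F_{r₀}) ≥ ε. This proves (∗) and completes the proof of Theorem 1. ∎
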